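\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\VV}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}

\title{The problem of the smooth convex billiard\\ of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical convex billiards of positive metric entropy all have corners or jumps of curvature. We construct billiards of positive metric entropy whose boundary is {\it infinitely smooth} and has {\it positive curvature}. They exist in every $C^\infty$ neighborhood of every ellipse, including the circle. The construction inserts small mirrors in the boundary and magnifies their effect by repeated reflections through the foci. In this way any area-preserving map of the plane is approximated by a rescaled iterate of a billiard map, while finitely many prescribed invariant curves are preserved {\it exactly}.
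\end{abstract}

\section{Introduction}

In 1973, V. Lazutkin \cite{La} proved that a billiard in a sufficiently smooth convex table of positive curvature has a set of caustics of positive measure. Such a billiard is never ergodic. His theorem leaves open whether chaotic trajectories can occupy another set of positive measure, that is, whether the entropy with respect to the Liouville measure (the {\it metric entropy}) can be positive.

Positivity of entropy has been established in three neighboring settings.

(i) {\it Convex tables with singular boundary.} The first example is the Bunimovich stadium \cite{Bu}. Large classes of examples were found by Wojtkowski \cite{Wo}, Markarian \cite{Ma} and Donnay \cite{Do}. None of these convex tables is of class $C^2$.

(ii) {\it Smooth convex tables and topological entropy.} This entropy is generically positive \cite{Ch}. It is produced, however, by horseshoes, which have measure zero.

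(iii) {\it General smooth area-preserving maps.} Examples of positive metric entropy were given by Katok \cite{Ka} and Przytycki \cite{Pr}. Berger and Turaev \cite{BT} proved Herman's conjecture that such maps exist arbitrarily $C^\infty$-close to the identity of the disc.

\noindent One case is missing from this list:

(iv) {\it smooth convex tables and metric entropy.}

\noindent The question of whether this entropy can be positive is recorded in Gutkin's survey \cite{Gu}. As far as we know, it has been open even for convex tables of class $C^2$. We answer it affirmatively in the class $C^\infty$. The theorem of \cite{BT} does not apply here, since it perturbs a map by a function of two variables, whereas a table is described by a function of one variable.

Our construction resembles the method by which Plakhov and Aleksenko \cite{PA} solved Newton's problem for nonconvex bodies of revolution. They insert small mirrors in a convex boundary, arranged in confocal pairs, each pair compressing and redirecting a beam. In the limit the body recovers its shape but obeys a {\it modified law} of reflection, and the problem is solved for that law. In our setting, the two ends of an ellipse act as a confocal pair. A beam passing close to the foci is compressed toward the major axis and then expanded, and its deflections are magnified exponentially. Hence mirrors that tend to the ellipse in $C^\infty$ produce, in the limit, an arbitrary modified law.

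Several ideas are borrowed. The passage near the major axis is an instance of the separatrix map \cite{Chi}. Related rescalings near homoclinic orbits appear in \cite{GTS,BT} and, for billiards, in \cite{Ca}. Approximation of symplectic maps by compositions of shears is due to Turaev \cite{Tu}. The chaotic model of lemma \ref{l1} goes back to \cite{Ka,Pr}. The observation that it survives perturbations preserving its boundary is due to Berger and Turaev \cite{BT}, whose paper is the closest to ours. They repair the boundary by restoring heteroclinic connections with a shear. We repair it by a different argument, which makes no use of the dynamics on the boundary and works for actual mirrors. Its aim resembles that of edge-ray designs in nonimaging optics \cite{WMB}.

Let us fix the setting. A {\it table} is a convex plane domain whose support function $h\in C^\infty(\R/2\pi\Z)$ satisfies $h+h''>0$. The distance between tables is measured by the $C^k$ norms of support functions. Denote by $(\vf,p)$ the line $\langle z,(\cos\vf,\sin\vf)\rangle=p$ directed along $(-\sin\vf,\cos\vf)$. Suppose that it is reflected at the boundary point with outer normal $(\cos\psi,\sin\psi)$, making the angle $\delta\in(0,\pi)$ with the tangent. The billiard map $T_h:(\vf,p)\mapsto(\vf',p')$ is then given by
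\begin{equation}\label{bil}
\begin{aligned}
\vf&=\psi-\delta, & p&=h(\psi)\cos\delta-h'(\psi)\sin\delta,\\
\vf'&=\psi+\delta, & p'&=h(\psi)\cos\delta+h'(\psi)\sin\delta .
\end{aligned}
\end{equation}
Equivalently \cite{BM},
\begin{equation}\label{gen}
p'\,d\vf'-p\,d\vf=d\big(2h(\psi)\sin\delta\big).
\end{equation}
The map preserves the Liouville form $d\vf\wedge dp$. By Pesin's formula \cite{Pe,KS}, its metric entropy is the integral of the largest Lyapunov exponent over the normalized Liouville measure. We therefore have to make this exponent positive on a set of positive area.

Section 2 contains the theorems and the three lemmas on which they rest. The proofs are collected in section 3.

\section{Statement of the results}

All maps below are of class $C^\infty$. A map of the plane is {\it symplectic} if it preserves $dx\wedge dy$. We write $\|\cdot\|_k$ for the largest supremum of the derivatives of order at most $k$. Convergence of maps means convergence with all derivatives on compact sets.

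\begin{theorem}\label{t1}
Every $C^\infty$ neighborhood of an ellipse $E$ contains a table of positive metric entropy. If $E$ is not a circle, the boundary of this table can be chosen to coincide with $\partial E$ outside any prescribed open arc.
\end{theorem}

This theorem is a consequence of the following lemma and of a general realization theorem.

\begin{lemma}\label{l1}
There exist a symplectic diffeomorphism $F$ of $\R^2$ and a compact $F$-invariant domain $I$, bounded by a union $\Gamma$ of four disjoint smooth closed curves, with the following property. If a symplectic embedding $\tilde F$ is sufficiently $C^2$-close to $F$ on a disc containing $I$ in its interior, and $\tilde F(\Gamma)=\Gamma$, then $\tilde F(I)=I$ and the largest Lyapunov exponent of $\tilde F$ is at least $\ln 2$ almost everywhere in $I$.
\end{lemma}

By a {\it chart} we mean an embedding $Z$ of a plane disc in the space of lines with constant Jacobian.

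\begin{theorem}\label{t2}
Let $E$ be a noncircular ellipse and $\Lambda$ an open arc of $\partial E$. Let $F$ be a symplectic diffeomorphism of $\R^2$, let $\Gamma$ be a finite union of disjoint smooth closed curves with $F(\Gamma)=\Gamma$, and let $B$ be a closed disc containing $\Gamma$ in its interior. For any $k$ and $\ve>0$ there exist a table, with billiard map $\tilde T$, a chart $Z$ and an integer $Q\ge1$ such that

{\rm (a)} the table is $\ve$-close to $E$ in $C^k$ and coincides with it outside $\Lambda$;

{\rm (b)} the map $\tilde F=Z^{-1}\tilde T^QZ$ is defined on $B$ and is $\ve$-close to $F$ in $C^k(B)$;

{\rm (c)} $\tilde F(\Gamma)=\Gamma$.
\end{theorem}

Indeed, apply theorem \ref{t2} to the pair $F,\Gamma$ of lemma \ref{l1}. The exponent of $\tilde T$ is at least $(\ln2)/Q$ almost everywhere on $Z(I)$, so the entropy is positive. A circle is a $C^\infty$ limit of noncircular ellipses. This gives theorem \ref{t1}.

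Theorem \ref{t2} relies on two more lemmas. The first of them describes the modified law. Let $\VV$ be the space of smooth functions on $\R$ with all derivatives bounded. Put
$$
D(x,y)=(x+y,\,y),\qquad K[U](x,y)=(x,\,y+U'(x)),
$$
and call $K[U]$ the {\it kick} with potential $U$. To a Hamiltonian $H$ we assign the vector field $(-H_y,H_x)$, so that $U(x)$ generates $K[U]$.

A sequence of families of symplectic maps $K_n[U]$ will be called a sequence of {\it mirror kicks} if there are maps $\Theta^\pm_n$ and functions $m_n,b_n$, independent of $U$, with the following two properties.

(K1) One has $K_n[U]=\Psi_n^+[U]\circ\Psi_n^-[U]^{-1}$, where
$$
\Psi_n^\pm[U](z)=\Theta_n^\pm\big(z,\,U(m_n(z)),\,U'(m_n(z))\big).
$$
Here $m_n\to x$ and $\Theta_n^\pm(x,y,u_0,u_1)\to(x,\,y\pm a^\pm u_1)$, with constants $a^++a^-=1$.

(K2) The vector field $\frac{d}{d\tau}\big|_{\tau=0}K_n[U+\tau W]\circ K_n[U]^{-1}$ has a Hamiltonian equal to $b_n(z)W(m_n(z))$ at the point $\Psi_n^+[U](z)$. Here $b_n\to1$.

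In particular, $K_n[U]\to K[U]$ for each fixed $U$.

\begin{lemma}\label{l2}
Let $E,\Lambda,B$ be as in theorem \ref{t2}, and let $G_0,\dots,G_M$ be symplectic diffeomorphisms of $\R^2$. There exist charts $Z_n$, integers $Q_n$, and tables $\Omega_n(V)$ depending on $V=(V_1,\dots,V_M)\in\VV^M$, $\|V\|_2\le1$, such that

{\rm (a)} $\Omega_n(V)$ coincides with $E$ outside $\Lambda$, and its $C^k$ distance from $E$ is at most $\ve_{n,k}(1+\|V\|_k)$, where $\ve_{n,k}\to0$ as $n\to\infty$;

{\rm (b)} in the chart $Z_n$, the $Q_n$-th iterate of its billiard map equals on $B$
\begin{equation}\label{chain}
F_n[V]=G_{M,n}\circ K_{M,n}[V_M]\circ G_{M-1,n}\circ\dots\circ K_{1,n}[V_1]\circ G_{0,n}.
\end{equation}
The symplectic maps $G_{j,n}$ do not depend on $V$ and converge to $G_j$, and for each $j$ the $K_{j,n}$ form a sequence of mirror kicks.
\end{lemma}

The next lemma shows that finitely many functions of one variable suffice to control a closed curve. Each component of $\Gamma$ is parametrized by $s\in\R/\Z$.

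\begin{lemma}\label{l3}
Let $\Gamma$ be a finite union of disjoint smooth closed curves. There exist $\eta>0$ and symplectic diffeomorphisms $Y_1,\dots,Y_M$ of $\R^2$, with first coordinates $X_1,\dots,X_M$, having the following property. If $m_j,b_j\in C^\infty(\Gamma)$ satisfy $\|m_j-X_j|_\Gamma\|_2\le\eta$ and $\|b_j-1\|_2\le\eta$, then the operator
$$
\LL:\VV^M\to C^\infty(\Gamma),\qquad \LL W=\sum_{j=1}^M b_j\cdot(W_j\circ m_j),
$$
has a linear right inverse $\RR$ such that
\begin{equation}\label{tameR}
\|\RR f\|_k\le C_k\big(\|f\|_k+\mu_k\|f\|_2\big),\qquad k\ge2 .
\end{equation}
Here $\mu_k=1+\sum_j(\|m_j\|_k+\|b_j\|_k)$, and the constants $C_k$ do not depend on $m_j,b_j$.
\end{lemma}

Let us compare the outcome with cases (i)--(iii). In contrast to (i), Lazutkin's theorem applies to our tables, so that regular and chaotic trajectories both occupy sets of positive measure. In contrast to (ii), the chaotic set has positive area, although this area is very small. As in (iii), the examples accumulate on an integrable system in the $C^\infty$ topology. The construction uses cutoff functions and gives no analytic examples. We also do not prove that positive entropy is dense among all tables.

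\section{Proofs of the results}

We shall use the standard estimates for $C^k$ norms (see \cite{Ha}, part II). These are the interpolation inequalities (the norm $\|f\|_k$ is logarithmically convex in $k$, up to constants) and the bounds
$$
\|fg\|_k\le C_k(\|f\|_k\|g\|_0+\|f\|_0\|g\|_k),
$$
$$
\|f\circ g\|_k\le C_k(\|f\|_k+\|g\|_k\|f\|_1),\qquad \|g^{-1}\|_k\le C_k(1+\|g\|_k).
$$
In the second line $\|g\|_1$ is assumed bounded, and in the last inequality $(dg)^{-1}$ is assumed bounded as well.

We also note that if $\varrho>0$ is constant outside a compact set, then
\begin{equation}\label{straight}
(x,y)\mapsto\Big(x,\ \int_0^y\varrho(x,y')\,dy'\Big)
\end{equation}
is a diffeomorphism of $\R^2$. It takes $\varrho\,dx\wedge dy$ to $dx\wedge dy$ and keeps the first coordinate.

\subsection{Proof of lemma \ref{l1}}

The automorphism $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ of the torus $\R^2/\Z^2$ has orthogonal eigendirections and eigenvalues $e^{\pm\sigma}=3\pm2\sqrt2$. It fixes the four points satisfying $z=-z$. Remove these points and identify $z$ with $-z$. The result is a sphere with four punctures, carrying a flat metric and an orthonormal eigenframe defined up to sign.

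Near a puncture let $\rho$ be half the squared distance to it, and let $\theta\in\R/\pi\Z$ be the polar angle measured from the unstable direction. The area form is $d\rho\wedge d\theta$, and the map is the time-one map of a Hamiltonian $\pm\sigma\rho\sin2\theta$. Fill each puncture with a disc by letting $\rho$ run down to $-1$, the value $-1$ corresponding to the center. Extend the Hamiltonian by the same formula, with a cutoff near $\rho=-1$. We obtain an area-preserving diffeomorphism of a sphere. It preserves the four circles $\rho=0$ and is the identity near the four centers.

Delete one center and identify the rest with $\R^2$. The map is now compactly supported, so we may change the area form near infinity and straighten it by (\ref{straight}). This defines $F$. Let $\Gamma$ be the union of the circles $\rho=0$ and $I$ the domain between them. In the interior of $I$ the matrix of $dF$ in the eigenframe is $\pm{\rm diag}(e^\sigma,e^{-\sigma})$.

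Let $\tilde F$ be as in the lemma. Then $\tilde F(I)$ is a domain close to $I$ with the same boundary, and so equals $I$. We claim that the matrix of $d\tilde F$ in the eigenframe is uniformly close to that of $dF$ throughout the interior of $I$. This needs checking only near $\Gamma$. There we can write $\tilde F(\rho,\theta)=(\rho\alpha,\vartheta)$, where the functions $\alpha>0$ and $\vartheta$ are $C^1$-close to those of $F$. The flat metric is $d\rho^2/(2\rho)+2\rho\,d\theta^2$. In the orthonormal polar frames the differential is
$$
\begin{pmatrix}(\alpha+\rho\alpha_\rho)/\sqrt\alpha&\ \alpha_\theta/(2\sqrt\alpha)\\ 2\rho\sqrt\alpha\,\vartheta_\rho&\ \sqrt\alpha\,\vartheta_\theta\end{pmatrix}.
$$
These frames differ from the eigenframe by rotations through $\theta$ and $\vartheta$, and the claim follows.

Consequently $d\tilde F$ preserves the cone $|v_2|\le|v_1|$ and at least doubles $|v_1|$ on it. Almost every orbit returns infinitely often to a compact subset of the interior of $I$, where the flat and Euclidean metrics are comparable. Since the largest exponent exists almost everywhere, it is at least $\ln2$.

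\subsection{Proof of lemma \ref{l2}}

{\bf 1.} {\it Rays near the foci.} Let $h$ be the support function of $E$, let $T=T_h$, and place the foci at $(\pm c,0)$. The product of the signed distances from the foci to a line,
$$
J=p^2-c^2\cos^2\vf,
$$
is the classical first integral of $T$. For small $J>0$ the invariant curve $p=\sqrt{J+c^2\cos^2\vf}$ consists of the positively oriented tangents to a confocal ellipse. Each point of $\partial E$ is hit by exactly one line of this curve. On the curve put
$$
t=\int_0^\vf\frac{d\vf}{2p},\qquad \ell(J)=\int_0^{2\pi}\frac{d\vf}{2p},
$$
so that $t$ is defined modulo $\ell(J)$. We have $d\vf\wedge dp=dt\wedge dJ$. Therefore $T$ commutes with the flow of $\partial/\partial t$ and acts on each curve as a shift. Differentiating under the integral sign, and rescaling $\vf$ by $\sqrt J$ near the zeros of $\cos\vf$, we find that as $J\to0^+$
\begin{equation}\label{ell}
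J\ell'(J)\to-1/c,\qquad \ell^{(i)}(J)=O(J^{-i}),\quad i\ge1 .
\end{equation}

The coordinates $(t,J)$, with $t\in\R$, remain smooth near the pencil $p=c\cos\vf$, $|\vf|<\pi/2$, of upward lines through the right focus. The map $T$ sends this pencil to the pencil of downward lines through the left focus. The half-turn about the center, which acts for $J>0$ as the shift by $\ell/2$, brings it back. The composition thus has the form $(t,J)\mapsto(t-\omega(J),J)$, with $\omega$ smooth at $0$. It takes the line $\vf=0$ of the pencil to a line with $\vf<0$, so $\omega(0)>0$. Hence
\begin{equation}\label{shift}
T(t,J)=\big(t+\ell(J)/2-\omega(J),\ J\big),\qquad J>0 .
\end{equation}

Near the pencil, $\psi,\delta,p,p'$ are smooth functions of $(t,J)$, and
$$
\frac{\partial\psi}{\partial t}=\frac12\,\frac{\partial(\vf+\vf')}{\partial t}=p+p'>0 .
$$
The lines of the pencil hit all of the open upper half of $\partial E$. By symmetry we may assume that one of them, $t=t_*$, hits $\Lambda$.

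\medskip
{\bf 2.} {\it A periodic beam.} Fix an even number $q$. For large odd $\nu$ choose $J_\nu$ so that
$$
\ell(J_\nu)=(2\nu+4/q)\,\omega(J_\nu).
$$
By (\ref{ell}) this is possible, with $J_\nu\to0$ exponentially fast. Put $d=2\omega(J_\nu)/q$ and $Q=\nu q+2$. At $J=J_\nu$ we have $\ell=Qd$, and both $\ell/2$ and $\omega$ are multiples of $d$. By (\ref{shift}), $T^\nu$ is the shift by $d$ and $T^2$ is the shift by $-qd$. Hence the $Q$ points of $t_*+d\Z$ form a single periodic orbit. It visits the points
$$
t_j=t_*+jd,\qquad j=0,\dots,q-1,
$$
at intervals of $\nu$ steps, and returns from $t_{q-1}$ to $t_0$ in $\nu+2$ steps.

Near the $j$-th of these points introduce the chart
\begin{equation}\label{chart}
t=t_j+x/\nu,\qquad J=J_\nu(1-2cy/\nu).
\end{equation}
In all these charts $d\vf\wedge dp=\kappa\,dx\wedge dy$, where $\kappa=-2cJ_\nu/\nu^2$. The passage from one chart to the next is
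$$
(x,y)\mapsto\big(x+\nu(g(J)-g(J_\nu)),\ y\big),\qquad g=\ell/2-\nu'\omega,\quad \nu'\in\{\nu,\nu+2\}.
$$
By (\ref{ell}), the first $y$-derivative of $\nu g(J)$ tends to $1$ and the higher ones tend to $0$. Thus the passage converges to $D$ as $\nu\to\infty$.

For bounded $x,y$ we have $\ell(J)-\ell(J_\nu)=O(1/\nu)$ and $\nu(\omega(J)-\omega(J_\nu))=O(J_\nu)$. Therefore, at every intermediate step of a passage, the $t$-coordinate is within $O(1/\nu)$ of the corresponding point of the periodic orbit. Modulo $\ell(J)$, it stays at distance at least $d-O(1/\nu)$ from all the $t_j$. Note that $d\to2\omega(0)/q>0$.

\medskip
{\bf 3.} {\it Small mirrors.} Let the subscript $j$ denote values at $(t_j,J_\nu)$. Given compactly supported potentials $U_0,\dots,U_{q-1}$, add to $h$ the functions
\begin{equation}\label{mirror}
v_j(\psi)=\frac{\kappa}{2\sin\delta_j}\,U_j(m),\qquad m=\frac{\nu(\psi-\psi_j)}{p_j+p_j'} .
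\end{equation}
We have $\|v_j\|_k\le C_kJ_\nu\nu^{k-2}\|U_j\|_k$, so the new tables converge to $E$ in $C^\infty$. The supports have size $O(1/\nu)$ and are disjoint for large $\nu$. By step 2, and since each boundary point is hit by only one line of a given invariant curve, the intermediate reflections of a passage occur outside the supports. The $Q$-th iterate of the new billiard map is therefore an alternating composition of the passages with the maps $T^{-1}T_{h+v_j}$.

Let us check that these maps are mirror kicks. Write $v=v_j$, and let $z$ be the line reflected in $E$ with the data $(\psi,\delta)$. By (\ref{bil}), the reflection in the new table with the same data sends $\Psi^-(z)$ to $T\Psi^+(z)$, where, in the coordinates $(\vf,p)$,
\begin{align*}
\Psi^-(z)&=z+(0,\ v\cos\delta-v'\sin\delta),\\
T\Psi^+(z)&=Tz+(0,\ v\cos\delta+v'\sin\delta).
\end{align*}
Thus $T^{-1}T_{h+v}=\Psi^+\circ(\Psi^-)^{-1}$. In the coordinates $(t,J)$, the differences $\Psi^\pm(z)-z$ have the form $vA^\pm+v'B^\pm$, where $A^\pm,B^\pm$ are smooth functions of $(t,J,v,v')$ independent of $\nu$. Since $\partial J/\partial p=2p$ and $J\circ T=J$, the $J$-components of $B^-$ and $B^+$ at $v=v'=0$ are $-2p\sin\delta$ and $2p'\sin\delta$.

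Now substitute (\ref{chart}) and (\ref{mirror}). The function $m$ converges to $x$. The displacement in $x$ is $O(J_\nu)$, and the contribution of $v$ to the displacement in $y$ is $O(1/\nu)$. The contribution of $v'$ converges to $-a^-U_j'$ for $\Psi^-$ and to $a^+U_j'$ for $\Psi^+$, where
$$
a^-=\lim\frac{p_j}{p_j+p_j'},\qquad a^+=\lim\frac{p_j'}{p_j+p_j'} .
$$
All of this holds with derivatives with respect to $x,y$ and to the values $U_j,U_j'$, regarded as independent variables. This is (K1).

Next, replace $v$ by $v+\tau w$ and differentiate (\ref{gen}) in $\tau$, keeping the incoming line fixed. We get
$$
\dot p'\,d\vf'-\dot\vf'\,dp'=d\big(2w(\psi)\sin\delta\big).
$$
Dividing by $\kappa$ gives (K2), with $b=\sin\delta/\sin\delta_j\to1$.

We conclude that every composition of an even number of factors $DK[U]$ is a limit of rescaled billiard maps. The potentials need not be compactly supported, since they can be cut off outside the intervals actually visited.

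\medskip
{\bf 4.} {\it Arbitrary maps.} Let $\GG$ be the semigroup generated by the maps $DK[U]$, $U\in C^\infty(\R)$. We recall, following \cite{Tu}, why it is dense among the symplectic diffeomorphisms of $\R^2$.

The linear map $P=DK[-x^2]$ has trace zero, so $P^4={\rm id}$. Hence $K[U+x^2]=P^3DK[U]$ and $D^{-1}=K[-x^2]P^3$ belong to $\GG$. Thus $\GG$ is a group containing all kicks. The linear kicks and their conjugates by $D$ generate $SL_2(\R)$. It follows that $\GG$ contains the flow of every Hamiltonian that is a function of a linear form.

Any symplectic diffeomorphism $G$ is joined to the identity by a Hamiltonian isotopy: use a translation, the path $(G(\tau z)-G(0))/\tau$, and a path in $SL_2(\R)$. On a large compact set approximate its Hamiltonian by one that is polynomial in $x,y$. A polynomial is a sum of polynomials of linear forms. Composing the flows of the summands over short time steps, we approximate $G$ by elements of $\GG$.

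Now fix $n$. Approximate $G_0$ and the maps $G_jD^{-1}$, $j\ge1$, by elements of $\GG$, to within $1/n$ in $C^n$ on the disc of radius $n$. Insert the factors $DK[V_j]$ between them. Then append a word representing $D^{-i}$, followed by $i$ factors $DK[0]$. The map $D^{-i}$ is conjugate to a linear kick by a quarter-turn, so the length of its word can be taken independent of $i$. Choose $i$ so that the total number $q$ of factors is even, and so large that the points $t_j$ preceding the last $i$ lie within $1/n$ of $t_*$. For large $n$, all nontrivial mirrors then lie in $\Lambda$, and the constants $a^\pm$ tend to their values at $t_*$.

Apply steps 2 and 3 to this word. For the potentials $V_j$ use a fixed cutoff, equal to $1$ on a large interval. Take $\nu$ so large that the fixed blocks and the data $\Theta^\pm,m,b$ are within $1/n$ of their limits in $C^n$ on balls of radius $n$. Require also that the fixed mirrors be smaller than $1/n$ in $C^n$, and that $J_\nu\nu^n<1/n$. This gives (a) and (b).

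\subsection{Proof of lemma \ref{l3}}

A vertical line entering a closed curve must also leave it, so a kick always acts on several arcs at once. We arrange for one of these arcs to dominate in the higher derivatives.

Let $\Gamma$ have $\gamma$ components. For each of them choose a line that meets it and is transversal to $\Gamma$. Let $\beta$ bound the number of points of $\Gamma$ on each of these lines. Take an integer $L$ with $512\gamma\beta^3/L\le1/16$. Cover each component by the $L$ arcs $[(i-2)/L,(i+2)/L]$, and denote all these arcs by $A_1,\dots,A_{\gamma L}$. Let $\chi_j$ be a smooth partition of unity supported in their middle halves.

For each $j\le\gamma L$ we construct $Y_j$ so that its first coordinate $X_j$ has the following properties:

-- it maps $A_j$ onto $[-2,2]$ and is affine in $s$ there, with slope $\pm L$;

-- it maps each of at most $\beta$ further arcs, the {\it slow} arcs, onto $[-2,2]$ and is affine in $s$ there, with slope $\pm8\beta$;

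-- it satisfies $|X_j|>2$ on the rest of $\Gamma$.

\noindent To do so, take the line chosen for the component containing $A_j$. Let $X$ be an affine function vanishing on it, so steep that the strip $|X|\le2$ meets $\Gamma$ in arcs mapped diffeomorphically onto $[-2,2]$. The required arcs have total length at most $1/2+4/L<1$. Hence an orientation-preserving diffeomorphism of the components carries them onto the arcs in the strip, with the required parametrizations and with $A_j$ in its given position. Extend it through a collar to a compactly supported diffeomorphism $\Phi$ of the plane, and put $X_j=X\circ\Phi$. This is the first coordinate of an orientation-preserving diffeomorphism that is affine near infinity. Formula (\ref{straight}) makes that diffeomorphism symplectic without changing $X_j$.

For $\eta$ small, $m_j$ is invertible on $A_j$. Define
$$
(\RR_0f)_j=(\chi_jf/b_j)\circ(m_j|_{A_j})^{-1},\qquad j\le\gamma L,
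$$
extended by zero. These functions are supported in $(-3/2,3/2)$, and $\RR_0$ satisfies an estimate of the form (\ref{tameR}). The $j$-th term of $\LL\RR_0f$ equals $\chi_jf$ on $A_j$ and vanishes outside $A_j$ and the slow arcs. On a slow arc it equals $a\cdot(f\circ g)$, where
$$
g=(m_j|_{A_j})^{-1}\circ m_j,\quad |g'|\le16\beta/L,\qquad a=b_j\cdot(\chi_j/b_j)\circ g,\quad |a|\le2 .
$$
Thus $\LL\RR_0={\rm Id}+\EE_0$, where $\EE_0f$ is a sum of at most $\gamma\beta L$ such terms.

In the $k$-th derivative of $a\cdot(f\circ g)$, the only term containing $f^{(k)}$ is $a\,(g')^k\,f^{(k)}\circ g$. The other terms are estimated by interpolation. Since $2\gamma\beta L(16\beta/L)^2\le1/16$, we obtain
\begin{equation}\label{E0}
\|\EE_0f\|_k\le\tfrac1{16}\|f\|_k+C_k\big(\|f\|_{k-1}+\mu_k\|f\|_1\big),\qquad k\ge2 .
\end{equation}
In particular, $\|\EE_0f\|_2\le\frac1{16}\|f\|_2+C_*\|f\|_1$, where $C_*$ depends only on the choices made so far.

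It remains to treat the low frequencies. Let $\Pi$ be a Fej\'er mean on each component, of order so high that $C_*\|f-\Pi f\|_1\le\frac18\|f\|_2$. Since $\|f-\Pi f\|_k\le2\|f\|_k$, we have
$$
\|\EE_0(f-\Pi f)\|_2\le\tfrac14\|f\|_2 .
$$
Write $\Pi f=\sum_{i=1}^{i_0}\lambda_i(f)e_i$, where the $e_i$ are sines and cosines and $|\lambda_i(f)|\le2\|f\|_0$. Each $e_i$ is approximated in $C^2(\Gamma)$ by polynomials in $x,y$, hence by sums of functions of linear forms. Add finitely many maps $Y_j\in SL_2(\R)$ having multiples of these forms as first coordinates. After decreasing $\eta$, we get fixed elements $W^{(i)}\in\VV^M$ such that
$$
\|\LL W^{(i)}-e_i\|_2\le1/(8i_0)
$$
for all admissible $m_j,b_j$. Put
$$
\RR_1f=\RR_0(f-\Pi f)+\sum_i\lambda_i(f)W^{(i)},\qquad \LL\RR_1={\rm Id}+\EE .
$$
The preceding estimates, together with (\ref{E0}) and interpolation of $\|f\|_{k-1}$, give
$$
\|\EE f\|_2\le\tfrac12\|f\|_2,\qquad \|\EE f\|_k\le\tfrac12\|f\|_k+C_k\mu_k\|f\|_2 .
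$$
Hence $\sum_{i\ge0}\|\EE^if\|_2\le2\|f\|_2$ and $\sum_{i\ge0}\|\EE^if\|_k\le2\|f\|_k+4C_k\mu_k\|f\|_2$. The operator $\RR=\RR_1\sum_{i\ge0}(-\EE)^i$ is therefore a right inverse of $\LL$ and satisfies (\ref{tameR}).

\subsection{Proof of theorem \ref{t2}}

Take $Y_1,\dots,Y_M$ from lemma \ref{l3} and apply lemma \ref{l2} with
$$
G_0=Y_1F,\qquad G_j=Y_{j+1}Y_j^{-1}\quad(0<j<M),\qquad G_M=Y_M^{-1}.
$$
Then $F_n[0]\to F$. Fix an integer $r\ge5$ exceeding the index $k$ of the theorem by at least $2$; from now on $k$ is a free index. It suffices to find, for all large $n$, an element $V\in\VV^M$ with $\|V\|_r$ as small as we please and $F_n[V](\Gamma)=\Gamma$.

Choose coordinates $(s,u)$ near $\Gamma$ in which $\Gamma=\{u=0\}$ and $dx\wedge dy=ds\wedge du$. Let $n$ be large and $\|V\|_r\le\rho$, with $\rho$ small. Then $F_n[V](\Gamma)$ is the graph $u=N(V)(s)$ of a smooth function. Both $F$ and $F_n[V]$ preserve the areas enclosed by the components of $\Gamma$, so $N(V)$ has zero mean on each component. We must solve $N(V)=0$, knowing that $N(0)\to0$ as $n\to\infty$.

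Consider the orbit that ends at the point of the graph with coordinate $s$. Let $m_j(s)$ and $b_j(s)$ be the values of the functions $m_n$ and $b_n$ of (K2) at its passage through the $j$-th kick. The factors in (\ref{chain}) are symplectic. So by (K2), a variation $W$ of $V$ moves the graph by a Hamiltonian vector field whose Hamiltonian $H$ equals $\sum_jb_j\cdot(W_j\circ m_j)$ on the graph. The variation of $N$ is $H_s+N'H_u$. In other words,
\begin{equation}\label{lin}
dN(V)\,W=\frac{d}{ds}\sum_{j=1}^Mb_j\cdot(W_j\circ m_j).
\end{equation}
For $V=0$ and $n\to\infty$ we have $m_j\to X_j|_\Gamma$ and $b_j\to1$.

By (K1), the functions $N(V),m_j,b_j$ are obtained from $V$ and $V'$ by a fixed number of compositions and inversions. The auxiliary maps involved are bounded in every $C^k$ uniformly in $n$, and the inverted maps have uniformly invertible differentials. The standard estimates therefore give, with constants independent of $n$,
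\begin{gather}
\|N(V)\|_k+\mu_k\le C_k(1+\|V\|_{k+1}),\label{A}\\
\|dN(V)W\|_2\le C\|W\|_r,\label{B1}\\
\|N(V+W)-N(V)-dN(V)W\|_2\le C\|W\|_r^2 .\label{B2}
\end{gather}
Here $V$ and $V+W$ lie in the ball of radius $\rho$. Inequality (\ref{B2}) holds because the second variation of $N$, measured in $C^2$, involves at most five derivatives of $V$ and $W$.

In the same way, $m_j,b_j\in C^2$ depend on $V\in C^r$ in a uniformly Lipschitz manner. Hence lemma \ref{l3} applies for small $\rho$ and large $n$. Applying $\RR$ to a primitive and using (\ref{lin}), we obtain a right inverse $R_V$ of $dN(V)$ on functions of zero mean, with
\begin{equation}\label{C}
\|R_Vf\|_k\le C_k\big(\|f\|_k+(1+\|V\|_{k+1})\|f\|_2\big),\qquad k\ge2 .
\end{equation}

We finish by the Nash--Moser iteration \cite{Mo}, written out to show that it is uniform in $n$. Let $S_\theta$ be the usual convolution smoothing on $\VV$. For $l\le k$ and $\theta\ge1$ it satisfies
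$$
\|S_\theta W\|_k\le C_k\theta^{k-l}\|W\|_l,\qquad \|W-S_\theta W\|_l\le C_k\theta^{l-k}\|W\|_k .
$$
Take $\theta_0\ge2$ and $V^0=0$, and put
$$
\theta_{i+1}=\theta_i^{3/2},\qquad W^i=-R_{V^i}N(V^i),\qquad V^{i+1}=V^i+S_{\theta_i}W^i .
$$
Write $e_i=\|N(V^i)\|_2$. As long as the iterates stay in the ball, (\ref{A}) and (\ref{C}) yield
$$
\|W^i\|_2\le Ce_i,\qquad \|W^i\|_k\le C_k(1+\|V^i\|_{k+1}),
$$
and hence
$$
1+\|V^{i+1}\|_{k+1}\le C_k\theta_i\,(1+\|V^i\|_{k+1}).
$$
Since $\theta_0\cdots\theta_{i-1}\le\theta_i^2$, it follows that
\begin{equation}\label{high}
\|W^i\|_k\le C_k'\theta_i^3,
\end{equation}
with $C_k'$ independent of $i$, $\theta_0$ and $n$.

We show by induction that $e_i\le\theta_i^{-6r}$. If this holds up to the index $i$, then $\|V^{l+1}-V^l\|_r\le C\theta_l^{-5r}$ for $l\le i$. Thus $\|V^{i+1}\|_r\le C\theta_0^{-5r}\le\rho$ for large $\theta_0$. By (\ref{B1}), (\ref{B2}), and (\ref{high}) with $k=11r+3$,
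$$
e_{i+1}\le C\|W^i-S_{\theta_i}W^i\|_r+C\|S_{\theta_i}W^i\|_r^2\le C\theta_i^{-10r}\le\theta_{i+1}^{-6r},
$$
again for large $\theta_0$. Fix such a $\theta_0$. The initial inequality $e_0\le\theta_0^{-6r}$ then holds for all large $n$.

Interpolation between $\|W^i\|_0\le C\theta_i^{-6r}$ and (\ref{high}) gives $\|W^i\|_k\le C_k\theta_i^{(3-6r)/2}$ for every $k$. So $V^i$ converges in every $C^k$ to some $V\in\VV^M$ with $N(V)=0$ and $\|V\|_r\le C\theta_0^{-5r}$. Taking $\theta_0$, and then $n$, sufficiently large, we see that the table $\Omega_n(V)$ satisfies (a), (b) and (c). This completes the proof of theorem \ref{t2}, and with it that of theorem \ref{t1}.

\medskip
To sum up, the chaotic table is an ellipse with finitely many small mirrors on one short arc. A thin beam passes near the foci and meets these mirrors one at a time. Most of them serve to imitate the map of lemma \ref{l1}. The remaining $M$ mirrors return the edge of the beam exactly to itself, so that the chaotic trajectories inside it never escape.

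\begin{thebibliography}{99}
\bibitem{BT} P. Berger and D. Turaev, On Herman's positive entropy conjecture. Adv. Math. 349 (2019), 1234--1288.
\bibitem{BM} M. Bialy and A. Mironov, Angular billiard and algebraic Birkhoff conjecture. Adv. Math. 313 (2017), 102--126.
\bibitem{Bu} L. Bunimovich, On the ergodic properties of nowhere dispersing billiards. Comm. Math. Phys. 65 (1979), 295--312.
\bibitem{Ca} K. Callis, Absolutely periodic billiard orbits of arbitrarily high order. arXiv preprint (2022).
\bibitem{Ch} J. Cheng, Variational approach to homoclinic orbits in twist maps and an application to billiard systems. Z. Angew. Math. Phys. 55 (2004), 400--419.
\bibitem{Chi} B. Chirikov, A universal instability of many-dimensional oscillator systems. Phys. Rep. 52 (1979), 263--379.
\bibitem{Do} V. Donnay, Using integrability to produce chaos: billiards with positive entropy. Comm. Math. Phys. 141 (1991), 225--257.
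\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. Nonlinearity 20 (2007), 241--275.
\bibitem{Gu} E. Gutkin, Billiard dynamics: an updated survey with the emphasis on open problems. Chaos 22 (2012), 026116.
\bibitem{Ha} R. Hamilton, The inverse function theorem of Nash and Moser. Bull. Amer. Math. Soc. 7 (1982), 65--222.
\bibitem{Ka} A. Katok, Bernoulli diffeomorphisms on surfaces. Ann. of Math. 110 (1979), 529--547.
\bibitem{KS} A. Katok and J.-M. Strelcyn, Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities. Lecture Notes in Math. 1222, Springer, 1986.
\bibitem{La} V. Lazutkin, The existence of caustics for a billiard problem in a convex domain. Math. USSR Izv. 7 (1973), 185--214.
\bibitem{Ma} R. Markarian, Billiards with Pesin region of measure one. Comm. Math. Phys. 118 (1988), 87--97.
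\bibitem{Mo} J. Moser, A new technique for the construction of solutions of nonlinear differential equations. Proc. Nat. Acad. Sci. USA 47 (1961), 1824--1831.
\bibitem{Pe} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory. Russian Math. Surveys 32:4 (1977), 55--114.
\bibitem{PA} A. Plakhov and A. Aleksenko, The problem of the body of revolution of minimal resistance. arXiv:0804.4020.
\bibitem{Pr} F. Przytycki, Examples of conservative diffeomorphisms of the two-dimensional torus with coexistence of elliptic and stochastic behaviour. Ergodic Theory Dynam. Systems 2 (1982), 439--463.
\bibitem{Tu} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps. Nonlinearity 16 (2003), 123--135.
\bibitem{WMB} R. Winston, J. C. Mi\~nano and P. Ben\'{\i}tez, Nonimaging Optics. Elsevier, 2005.
\bibitem{Wo} M. Wojtkowski, Principles for the design of billiards with nonvanishing Lyapunov exponents. Comm. Math. Phys. 105 (1986), 391--414.
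\end{thebibliography}

\end{document}
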